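\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\R{\operatorname{Re}}
\def\I{\operatorname{Im}}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\cP{\mathcal P}
\def\cW{\mathcal W}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Viscous instability and the critical Gevrey index of hydrostatic flows in a two-dimensional channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much regularity is needed to solve the hydrostatic Navier--Stokes equations between two no-slip walls. These equations are known to be well-posed for analytic data, and for convex data in the Gevrey class $3/2$. We treat general nondegenerate velocity profiles, with inflection points and back flow allowed. Apart from marginal cases, two explicit dispersion relations divide them into three classes. In the first, the problem is ill-posed in every non-analytic Gevrey class. In the second, it is well-posed in Gevrey $3/2$ and ill-posed in every larger Gevrey class, because of a viscous instability that couples the two walls. In the third, it is well-posed in Sobolev spaces. All three classes occur. The proof adapts the Rayleigh--Airy method of Grenier, Guo and Nguyen.
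\end{abstract}

\tableofcontents

\section{Introduction}

A fast viscous flow in a long thin channel is modelled by the boundary layer equations, with a pressure that adjusts itself to conserve the flux. The model has no horizontal diffusion, and its vertical velocity costs one horizontal derivative. It is therefore a basic question how smooth the data must be for the evolution to be well-posed. We show that the answer depends on the velocity profile, and that it is governed by a Tollmien--Schlichting dispersion relation as well as by the inviscid one.

The hydrostatic Navier--Stokes equations on $\TT\times(0,1)$ are
\begin{equation}\label{HNS}
u_t+uu_x+vu_y+P=u_{yy},\qquad u_x+v_y=0,\qquad (u,v)_{|y=0,1}=0 .
\end{equation}
The unknown $P(t,x)$ is the pressure gradient. Its mean in $x$ is a given constant $\bar P$, and $\bar P=0$ corresponds to a periodic pressure. A datum $u_0$ is called \emph{compatible} if
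$$u_{0|y=0,1}=0,\qquad \partial_x\int_0^1u_0\,dy=0,\qquad \partial_y^2u_{0|y=0,1}=P_0,$$
where $P_0(x)$ has mean $\bar P$ and differs by a constant from $\int_0^1(\partial_y^2u_0-\partial_xu_0^2)\,dy$. For $\bar P=0$ these are the conditions of \cite{GMV}. A \emph{profile} is a real function $U\in C^3([0,1])$ with $U(0)=U(1)=0$.

\medskip
{\bf Inviscid unstable profiles.} Renardy \cite{Ren} found that a zero of
$$\cP(c)=\int_0^1\frac{dy}{(U(y)-c)^2},\qquad \I c>0,$$
gives linear waves whose growth rate is proportional to the wave number $k$. Han-Kwan and Nguyen \cite{HN} proved nonlinear ill-posedness in the absence of viscosity. Without structural assumptions, \eqref{HNS} is accordingly studied for analytic data; see for instance \cite{PZZ}.

\medskip
{\bf Inviscid stable profiles.} The inviscid equations are well-posed in Sobolev spaces for convex data \cite{Bre,Gre,MW}. The no-slip condition destroys the energy estimate behind this result. For convex data, G\'erard-Varet, Masmoudi and Vicol \cite{GMV} solved \eqref{HNS} in the Gevrey class $9/8$. They asked for the optimal index, and whether Sobolev regularity might suffice. By analogy with the waves constructed in \cite{GGN}, they conjectured that the optimal index is $3/2$. They did not expect well-posedness of this kind for data with inflection points. G\'erard-Varet, Iyer and Maekawa \cite{GIM} and Wang and Wang \cite{WW} reached the index $3/2$, again under convexity. These works do not treat non-convex data, and they do not exhibit a viscous instability of \eqref{HNS}.

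\medskip
To state our results, let $\lambda_0=U'(0)$ and $\lambda_1=-U'(1)$ be the two wall shears. We call $U$ \emph{nondegenerate} if $\lambda_0\lambda_1(\lambda_0+\lambda_1)\neq0$, if $U''\ne0$ at the critical points, and if the critical values are distinct and nonzero. Let $\Sigma$ consist of $0$ and the critical values. Then $\cP$ extends continuously to $\{\I c\ge0\}\setminus\Sigma$. We say that $U$ is \emph{inviscid stable} if this extension has no zero.

For $\R\zeta\ge0$ and real $\lambda\neq0$, let $a(y;\zeta,\lambda)$ be the decaying solution of
$$a''=(\zeta+i\lambda y)a\quad(y>0),\qquad a'(0)=-1 .$$
We set
$$\mu(\zeta,\lambda)=\int_0^\infty a\,dy,\qquad \cW(\zeta)=\frac{\mu(\zeta,\lambda_0)}{\lambda_0}+\frac{\mu(\zeta,\lambda_1)}{\lambda_1},$$
and say that $U$ is \emph{wall stable} if $\cW$ has no zero in $\R\zeta\ge0$. Below, $D=-i\partial_x$ and $H^{m,j}=H^m(\TT;H^j(0,1))$.

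\begin{theorem}\label{thm-wp}
Let $\tau\ge0$, and let $u_0$ be a compatible datum with $e^{\tau\jb D^{2/3}}u_0\in H^{7,4}$. Assume that every profile $u_0(x,\cdot)$ is nondegenerate and inviscid stable. If $\tau=0$, assume also that every profile is wall stable. Then for some $T>0$, \eqref{HNS} has a unique solution with datum $u_0$ and $e^{\frac\tau2\jb D^{2/3}}u\in L^\infty(0,T;H^{4,2})$. All compatible data $\tilde u_0$ close to $u_0$ in the above norm have solutions on the same interval, and
$$\sup_{t\le T}\|u-\tilde u\|_{H^{1,2}}\le C\|e^{\tau\jb D^{2/3}}(u_0-\tilde u_0)\|_{H^{7,4}}.$$
\end{theorem}

\begin{theorem}\label{thm-ip}
Let $U$ be a smooth nondegenerate profile with $U''(0)=U''(1)=\bar P$, and let $u^s(t,y)$ be the shear solution of \eqref{HNS} with datum $U$. Assume one of the following.
\begin{itemize}
\item[(a)] $\cP$ has a zero in $\I c>0$, and $\sigma>1$.
\item[(b)] $U$ is inviscid stable, $\cW$ has a zero in $\R\zeta>0$, and $\sigma>3/2$.
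\end{itemize}
Then for all $\tau,T>0$ and $m\in\mathbb N$ there are compatible data $u_0^n$ with
$$0<\eps_n:=\|e^{\tau\jb D^{1/\sigma}}(u_0^n-U)\|_{H^{m,m}}\to0,$$
such that any solution $u^n\in L^\infty(0,T;H^{1,2})$ with datum $u^n_0$ satisfies
$$\sup_{t\le T}\|u^n-u^s\|_{H^{1,2}}\ge n\eps_n .$$
\end{theorem}

Ill-posedness thus means that there is no Lipschitz solution map, as in \cite{GN}. Near a nondegenerate shear flow, the two theorems give the following classification.
\begin{center}
\begin{tabular}{c|l|l}
Class & Profile & Cauchy problem\\ \hline
I & $\cP$ vanishes in $\I c>0$ & ill-posed for all $\sigma>1$\\
II & inviscid stable, $\cW$ vanishes in $\R\zeta>0$ & critical index $\sigma=3/2$\\
III & inviscid stable and wall stable & well-posed in Sobolev spaces
\end{tabular}
\end{center}
When the only zeros lie on the boundaries of the half-planes, we do not determine the critical index.

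\begin{theorem}\label{thm-ex}
{\rm(i)} If $\lambda_0\lambda_1>0$, then $U$ is wall stable.

{\rm(ii)} If $|1+\lambda_1/\lambda_0|$ is nonzero and smaller than an absolute constant, then $\cW$ has a zero in $\R\zeta>0$.

{\rm(iii)} Every profile with $U''\neq0$ on $(0,1)$ is in class III. Each of the three classes contains a smooth nondegenerate profile with $U''(0)=U''(1)=0$.
\end{theorem}

The index $3/2$ is therefore optimal among inviscid stable data. The instability responsible for it requires the flow to run in opposite directions along the two walls, and it is absent for convex data.

Our method comes from Grenier, Guo and Nguyen \cite{GGN}. They solve the Orr--Sommerfeld equation by inverting its Rayleigh and Airy parts separately. The Airy operator smooths the critical layer singularity, and the stability problem becomes a relation between slow and fast modes at the wall. We use this splitting to estimate the resolvent for all phase speeds, with enough gain to allow profiles that depend on $t$ and $x$. We also borrow the unknown $(u/U')'$ from Prandtl theory \cite{AWXY}, and the weight $1/|U''|$ from \cite{Gre,MW}. As in \cite{KMVW}, that weight is used only where monotonicity fails. The condition on $\cP$ is the analogue of the Penrose condition in \cite{HR}, and the condition on $\cW$ is of Kreiss--Lopatinskii type \cite{Kre}. For high frequency instabilities of related boundary layer models, see \cite{GD,DDGM}.

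\medskip
\noindent{\bf Notation.} We write $\|\cdot\|$ for the $L^2$ norm in all variables present, $\jb k=(1+k^2)^{1/2}$, and $d(y)=y(1-y)$. Constants implied by $\lesssim$, $\approx$ and $\cO$ do not depend on the frequencies or on the solution.

\section{Strategy of proof}

\subsection{Operators}

Let $X$ be the space of $u\in H^1_0(0,1)$ with $\|u\|_X^2=\|u'\|^2+\|du''\|^2<\infty$. For $u\in H^1_0$ of zero mean, put
$$\phi=\int_0^yu,\qquad\omega=u',\qquad q(U,u)=Uu-U'\phi .$$
Then \eqref{HNS} reads $u_t+q(u,u_x)+P=u_{yy}$. The Green function of $\phi''=\omega$ gives $|\phi|\lesssim\|d\omega\|$ on $[0,1]$, and $|u|\lesssim\|d\omega\|$ on interior intervals. Since $q'=U\omega-U''\phi$, we have, for $U$ vanishing at the walls,
\begin{equation}\label{bil}
\|q(U,u)\|_{H^1_0}\lesssim\min\big(\|U\|_X\|\omega\|,\ \|U\|_{H^2}\|d\omega\|\big).
\end{equation}

Let $\mathbb P$ be the orthogonal projection on $\mathcal H=\{u\in L^2:\partial_x\int_0^1u\,dy=0\}$. Its kernel consists of the functions $P(x)$ of zero mean. The Stokes operator $S=-\mathbb P\partial_y^2$, with Dirichlet conditions, is positive and self-adjoint on $\mathcal H$, and it acts on each Fourier mode separately. Unless stated otherwise, linear evolution problems are posed in $\mathcal H$ and understood through Duhamel's formula for $S$.

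\begin{lemma}\label{lem-stokes}
Let $|\arg\zeta|\le3\pi/4$ and $|\zeta|\ge1$. Let $u,f\in H^1_0(0,1)$ satisfy $\zeta u+P-u''=f$, where $P$ is a constant and either $P=0$ or $\int u=0$. Then
\begin{gather*}
|\zeta|\|u\|\lesssim\|f\|,\qquad \|u'\|\lesssim|\zeta|^{-1}\|f'\|+|\zeta|^{-3/4}\|f\|,\\
\|u''\|\lesssim|\zeta|^{-1/4}\|f'\|.
\end{gather*}
Consequently, for $f$ vanishing at the walls and $0<t\le1$,
\begin{equation}\label{semi}
\|e^{-tS}\mathbb Pf\|_{H^{m,2}}\lesssim t^{-3/4}\|f\|_{H^{m,1}}.
\end{equation}
\end{lemma}

\begin{proof}
Bounded $\zeta$ are covered by positivity. If $P=0$, use sine series. Otherwise, $u$ is the solution for $P=0$ minus $Pe$, where
$$e=\frac1\zeta\Big(1-\frac{\cosh\sqrt\zeta(y-1/2)}{\cosh(\sqrt\zeta/2)}\Big).$$
Since $\zeta\int e\to1$, we get $|P|\lesssim\|f\|$. Moreover $\|e'\|\lesssim|\zeta|^{-3/4}$ and $\|e''\|\lesssim|\zeta|^{-1/4}$. The contour integral for the semigroup gives \eqref{semi}.
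\end{proof}

\subsection{Outline of the argument}

Freezing the profile and taking Fourier transforms leads to
\begin{equation}\label{OS}
\zeta u+ikq(U,u)+P-u''=f,\qquad u,f\in H^1_0(0,1),\qquad\int_0^1u=0,
\end{equation}
with $\R\zeta\ge0$. By conjugation we may take $k>0$. Put
$$c=\frac{i\zeta}k,\qquad h=k^{-1/3},\qquad\ell=h+\I c,\qquad\Pi=\frac P{ik},\qquad\tilde f=\frac f{ik}.$$
Then \eqref{OS} is the integrated long wave Orr--Sommerfeld equation
\begin{equation}\label{M}
M:=(U-c)u-U'\phi=\tilde f-\Pi-ih^3u''.
\end{equation}
Sections 3 and 4 treat its Rayleigh and Airy parts. In Section 5 we reduce it to a scalar equation for $\Pi$. The coefficient of $\Pi$ is close to $\cP(c)$ when $c\approx1$, and to $ik^{1/3}\cW(k^{-2/3}\zeta)$ when $c$ is small. Away from the zeros of these functions we obtain a resolvent estimate.

Section 6 transfers this estimate to variable profiles, and Section 7 proves Theorem \ref{thm-wp}. In Section 8 we show that a zero produces an eigenvalue. The same estimate, used on a line to the left of that eigenvalue, then forces exponential growth.

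\section{Rayleigh equation}\label{sec-ray}

Let $U$ be close in $C^3$ to a fixed nondegenerate profile $U_\infty$. For $r>0$ small, let $B_r$ be the open $r$-neighborhood of the set of critical points of $U_\infty$. Then $|U'|\gtrsim1$ on $I=[0,1]\setminus B_r$. Fix a smooth function $\chi$ equal to $0$ on $B_{2r}$ and to $1$ outside $B_{3r}$.

\subsection{The displacement}

Define
\begin{gather*}
\psi=\Big(\frac u{U'}\Big)',\qquad A=\chi\frac u{U'}+(1-\chi)\frac\phi{U-c},\\
g=\chi\Big(\frac1{U'}\Big)',\qquad H=\frac{\chi'}{U'(U-c)}+\frac{1-\chi}{(U-c)^2}.
\end{gather*}
The definition of $M$ alone gives
\begin{equation}\label{good}
(U-c)\psi=(M/U')'\quad\text{on }I,
\end{equation}
and, outside those components of $B_{3r}$ on which $U-c$ may vanish,
\begin{equation}\label{disp}
A'=\chi\psi+HM,\qquad u=U'A+(1-\chi)\frac M{U-c}.
\end{equation}
Both $A$ and $M$ vanish at the walls. With $\kappa=1/\lambda_0+1/\lambda_1\neq0$, an integration by parts gives
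\begin{equation}\label{P}
\cP(c)=-\frac\kappa c+\int\frac g{U-c}+\int H .
\end{equation}
Since $g\in C^1$, this provides the continuous extension of $\cP$. For real $c\notin\Sigma$, Plemelj's formula yields
\begin{equation}\label{plem}
\I\cP(c)=-\pi\sum_{U(y)=c}\frac{U''(y)}{|U'(y)|^3}.
\end{equation}

\subsection{Near a critical point}

\begin{lemma}\label{lem-crit}
Let $|U''|\gtrsim1$ on $[y_1,y_2]$, and let $y_*\in(y_1,y_2)$ be a critical point with $|y_j-y_*|\gtrsim1$. Let $b$ be real, with $s=|b-U(y_*)|^{1/2}$ small. Suppose that $\varphi\in C^2$ satisfies
$$|(U-b)\varphi''-U''\varphi|\le E,\qquad|\varphi(y_j)|+|\varphi'(y_j)|\le E,\qquad|\varphi'|+|\varphi''|\le kE,$$
where $k\ge2$. Then $\tilde M=(U-b)\varphi'-U'\varphi$ satisfies
$$|\tilde M(y_*)|\lesssim sE,\qquad\text{and}\qquad|y-y_*||\varphi'(y)|\lesssim E\log k .$$
\end{lemma}

\begin{proof}
We have $|\tilde M'|\le E$. Suppose first that $U-b$ has zeros $y_\pm$. Then $|y_\pm-y_*|\approx s$, and the equation gives $|\varphi(y_+)|\lesssim E$. Thus $|\tilde M(y_+)|\lesssim sE$, and the first bound follows. If $U-b$ has no zero, then $|U-b|\approx s^2+(y-y_*)^2$. Integrating $(\varphi/(U-b))'=\tilde M/(U-b)^2$ over $[y_1,y_2]$ gives $s^{-3}|\tilde M(y_*)|\lesssim s^{-2}E$. In this case set $y_\pm=y_*$.

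The function $V=U'\varphi''-U''\varphi'$ satisfies $(U-b)V=U'\tilde M'-U''\tilde M$. Hence
$$|V|\lesssim E\,\frac{s+|y-y_*|}{|U-b|}\lesssim\frac E{\min_\pm|y-y_\pm|}.$$
Also $|V|\lesssim kE$, so $\|V\|_{L^1}\lesssim E\log k$. The second bound follows by integrating $(\varphi'/U')'=V/U'^2$ from the endpoint on the same side of $y_*$ as $y$.
\end{proof}

\section{Airy equations}

\subsection{The wall layer}

\begin{lemma}\label{lem-a}
Let $\delta=(|\zeta|+|\lambda|^{2/3})^{-1/2}$. Then $|a|+\delta|a'|\lesssim\delta e^{-y/(C\delta)}$. Moreover, uniformly for $\lambda_0,\lambda_1$ in compact subsets of $\RR\setminus\{0\}$,
\begin{equation}\label{Wlarge}
\zeta\cW(\zeta)=\kappa-2i\zeta^{-3/2}(1+o(1))\qquad(\zeta\to\infty,\ \R\zeta\ge0).
\end{equation}
\end{lemma}

\begin{proof}
For the first bound, scaling and conjugation allow us to take $\lambda=1$. Then
$$a(y)=-e^{-i\pi/6}\frac{Ai(z(y))}{Ai'(z(0))},\qquad z(y)=e^{i\pi/6}(y-i\zeta),$$
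and $-5\pi/6\le\arg z\le\pi/6$. In this sector $Ai$ and $Ai'$ have no zeros. By their classical asymptotics, their moduli are comparable to $\jb{|z|}^{\mp1/4}|e^{-2z^{3/2}/3}|$. Now
$$\partial_y\R\tfrac23z^{3/2}\ge\sqrt{|z|/2},\qquad\int_0^y|z|^{1/2}\gtrsim y(|\zeta|+y)^{1/2},$$
which gives the bound.

Integrating the equation for $a$ gives $\zeta\mu=1-i\lambda\int ya\,dy$. If $|\zeta|=1$ and $\lambda\to0$, the bound and the equation show that $a$ tends to $\zeta^{-1/2}e^{-\sqrt\zeta y}$, so that $\int ya\,dy$ tends to $\zeta^{-3/2}$. After rescaling, this is \eqref{Wlarge}.
\end{proof}

\subsection{The modified Airy operator}

Let $c$ be bounded, with $\I c\ge0$, and let $k$ be large. Put $\rho=|U-c|+h$ and $\rho_0=|c|+h$. On $H^1(I)$ define
$$B(\psi,\theta)=\int_I(U-c)\psi\theta-ih^3\psi'\theta',\qquad\tn\theta^2=\int_I\rho|\theta|^2+h^3|\theta'|^2 .$$
We shall use $\|\theta\|\lesssim\ell^{-1/2}\tn\theta$ and $\|\theta\|_\infty\lesssim h^{-1}\tn\theta$, together with $\int_I\rho^{-1}\lesssim\log k$ and $\int_I\rho^{-n}\lesssim\ell^{1-n}$ for $n>1$.

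\begin{lemma}\label{lem-coer}
If $|B(\psi,\theta)|\le E\tn\theta$ for all $\theta\in H^1(I)$, then $\tn\psi\lesssim E$.
\end{lemma}

\begin{proof}
Taking $\theta=\bar\psi$ gives $\I c\|\psi\|^2+h^3\|\psi'\|^2\le E\tn\psi$. Let $s(y)$ be $(U-\R c)/h$ truncated to $[-1,1]$. Then $\tn{s\bar\psi}\lesssim\tn\psi$, and the real part of $B(\psi,s\bar\psi)$ gives
$$\int(U-\R c)s|\psi|^2\lesssim E\tn\psi+h^2\|\psi'\|\|\psi\|\lesssim E\tn\psi+E^{1/2}\tn\psi^{3/2}.$$
The set where $|s|<1$ has length $\cO(h)$. By Poincar\'e's inequality, $h\|\psi\|^2$ is therefore controlled by the left side and $h^3\|\psi'\|^2$. Adding these bounds proves the lemma.
\end{proof}

\subsection{Smoothing of the singularity}

The next lemma provides a viscous replacement for $1/(U-c)$.

\begin{lemma}\label{lem-Theta}
Assume that $|U-c|\gtrsim1$ at the endpoints of $I$ other than $0$ and $1$. There is a function $\Theta$ on $I$ with $\|\Theta\|\lesssim\ell^{-1/2}$ such that, whenever $\|\theta\|_{H^1}\le1$,
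\begin{gather*}
\tn{\theta\Theta}\lesssim\sqrt{\log k},\qquad\Big|\int g\theta\Theta\Big|\lesssim1+|\log\rho_0|,\\
\Big|B(\psi,\theta\Theta)-\int\psi\theta\Big|\lesssim\Big(h^{1/2}+\frac{h^2}{\rho_0^2}\Big)\tn\psi\qquad(\psi\in H^1(I)).
\end{gather*}
If $k\to\infty$, $U\to U_\infty$ and $c\to c_\infty\ne0$, then $\int g\Theta\to\int g_\infty/(U_\infty-c_\infty-i0)$.
\end{lemma}

\begin{proof}
For $\I s\le0$ let $G(s)=i\int_0^\infty e^{-ist-t^3/3}\,dt$. Integration by parts gives
$$sG+iG''=1,\qquad|G^{(n)}|\lesssim(1+|s|)^{-1-n},\qquad G=s^{-1}+\cO(|s|^{-4}).$$
On each component of $I$, let $y_c$ minimize $|U-c|$, and set
$$h_c=h|U'(y_c)|^{2/3},\qquad\Theta=h_c^{-1}G\big((U-c)/h_c\big).$$
Then $|\Theta|\lesssim\rho^{-1}$ and $|\Theta'|\lesssim\rho^{-2}$, which gives the two norm bounds. Since $|U'-U'(y_c)|\lesssim\rho$, we have $(U-c)\Theta+ih^3\Theta''=1+\cO(h^3\rho^{-2})$. Therefore
$$B(\psi,\theta\Theta)-\int\psi\theta=\int\cO(h^3\rho^{-2})\psi\theta+ih^3\int\theta'(\psi\Theta'-\psi'\Theta)-ih^3[\psi\theta\Theta']_{\partial I}.$$
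The integrals are $\cO(h^{1/2}\tn\psi)$, and the boundary term is $\cO(h^2\rho_0^{-2}\tn\psi)$.

Let $L$ be the primitive of $G$ with $L(s)-\log s\to0$ at infinity, and put $\Lambda=\log h_c+L((U-c)/h_c)$. Then $\Lambda'=U'\Theta$ and $|\Lambda|\lesssim1+|\log\rho|$, and
$$\int g\theta\Theta=\Big[\frac{g\theta\Lambda}{U'}\Big]_0^1-\int\Big(\frac{g\theta}{U'}\Big)'\Lambda .$$
This gives the remaining bound. In the limit, $\Lambda$ is bounded in $L^2$ and tends to $\log(U_\infty-c_\infty-i0)$ almost everywhere and at the walls. The last assertion follows.
\end{proof}

\section{Slow and fast modes, and the resolvent estimate}

Let $\mathcal U\subset C^3$ be a compact set of nondegenerate profiles. A set $\Omega$ of pairs $(k,\zeta)$, with $k>0$ and $\R\zeta\ge0$, is \emph{admissible} if it contains no sequence with $k\to\infty$ along which $c$ tends to a zero of $\cP$, or $k^{-2/3}\zeta$ tends to a zero of $\cW$, for some profile in $\mathcal U$. For a solution of \eqref{OS}, put
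$$E_0=\ell^{-1/2}\|\tilde f\|_{H^1}+h\|\omega\|,\qquad E_1=h^{3/2}\|d\omega'\|+(\I c)^{1/2}\|d\omega\|.$$

\begin{proposition}\label{prop-res}
Let $\Omega$ be admissible and let $\eps_0,\eps>0$. There are $C,k_0,r_0>0$ with the following property. If the profile $U$ is within $r_0$ of $\mathcal U$ in $C^3$, $(k,\zeta)\in\Omega$ and $k\ge k_0$, then every solution of \eqref{OS} satisfies
\begin{align}
\|(u,\phi)\|_{L^2(|U'|\ge\eps_0)}&\le CE_0+\eps E_1,\label{resa}\\
\|\omega\|&\le Ck^{3/10}(\log k)(E_0+E_1).\label{resb}
\end{align}
\end{proposition}

The proof occupies this section. If the statement were false, it would fail with $C=k_0=1/r_0=n$ for every $n$. We may thus consider a sequence along which
$$k\to\infty,\qquad U\to U_\infty\in\mathcal U,\qquad c\to c_\infty\in\{\I c\ge0\}\cup\{\infty\}.$$
It suffices to prove both estimates along it, with a fixed $C$ and with $o(1)$ in place of $\eps$.

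Suppose that $c_\infty=\infty$, so that $k=o(|\zeta|)$. Lemma \ref{lem-stokes}, with source $f-ikq(U,u)$, gives first $|\zeta|\|u\|\lesssim\|f\|$ and then $\|\omega\|\lesssim|\zeta|^{-3/4}\|f\|_{H^1}$. Both estimates follow, because $E_0\gtrsim(k|\zeta|)^{-1/2}\|f\|_{H^1}$.

From now on $c_\infty$ is finite. Choose $r$ in Section \ref{sec-ray} so small that $|U'|<\eps_0$, $|U''|\gtrsim1$ and $d\gtrsim1$ on $B_{6r}$. We may also arrange that $|U-c|\gtrsim1$ on $B_{6r}$, with one exception: if $c_\infty$ is a critical value, this fails on exactly one component.

\subsection{The decomposition}

Multiply \eqref{good} by $\chi\theta$, integrate by parts, and insert \eqref{M}. The result is
\begin{equation}\label{weak}
B(\chi\psi,\theta)=-\Pi\Big(\frac{\theta(0)}{\lambda_0}+\frac{\theta(1)}{\lambda_1}+\int g\theta\Big)+\int F\theta+\mathcal R(\theta),
\end{equation}
where $F=\chi(\tilde f/U')'$ and
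$$\mathcal R(\theta)=ih^3\int\Big(\frac{\chi u''}{U'}-(\chi\psi)'\Big)\theta'+ih^3\int\frac{\chi'u''}{U'}\theta .$$
The second derivatives of $u$ cancel in the bracket. Hence
$$|\mathcal R(\theta)|\lesssim E_2\tn\theta,\qquad E_2:=h^{3/2}\|\omega\|+hE_1\le h^{1/2}(E_0+E_1).$$

Let $a_j=a(|y-j|;\zeta,k\lambda_j)$ on the component of $I$ that contains the wall $j$, and $a_j=0$ elsewhere. We define the fast part, the slow part and the amplitude by
$$\psi^f=-ik\Pi\Big(\frac{a_0}{\lambda_0}+\frac{a_1}{\lambda_1}\Big),\qquad\psi^s=\chi\psi-\psi^f,\qquad p=\frac{|\Pi|}{\rho_0}.$$
Here $\delta\approx(k\rho_0)^{-1/2}\le h$. Lemma \ref{lem-a} and scaling give
\begin{equation}\label{fast}
\begin{gathered}
\|\psi^f\|_{L^1}\lesssim p,\qquad\|\psi^f\|\lesssim k^{1/4}p,\\
\int\psi^f=-ik^{1/3}\cW(k^{-2/3}\zeta)\,\Pi+o(p).
\end{gathered}
\end{equation}
Up to an exponentially small endpoint term,
$$B(ika_j,\theta)=\theta(j)+ik\int(U-\lambda_j|y-j|)a_j\theta .$$
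The last term is $\cO(k\delta^{7/2}h^{-1/2}\tn\theta)=\cO(h\rho_0^{-1}\tn\theta)$. The fast part therefore removes the wall terms in \eqref{weak}:
\begin{equation}\label{weaks}
B(\psi^s,\theta)=\int(F-\Pi g)\theta+\cO\big((E_2+hp)\tn\theta\big).
\end{equation}
By Lemma \ref{lem-coer},
\begin{equation}\label{slow1}
\tn{\psi^s}\lesssim\ell^{-1/2}\|F\|+E_2+p\rho_0\sqrt{\log k}.
\end{equation}
Now use $\theta\Theta$ as the test function in \eqref{weaks}. Lemma \ref{lem-Theta} and \eqref{slow1} give, uniformly for $\|\theta\|_{H^1}\le1$,
\begin{equation}\label{slow2}
\int\psi^s\theta=-\Pi\int g\theta\Theta+\cO\big(\ell^{-1/2}\|F\|+E_2\sqrt{\log k}\big)+o(p).
\end{equation}

It follows that $|\int\chi\psi\theta|\lesssim p+E_0+o(E_1)$. By duality, the primitives of $\chi\psi$ starting from either wall have the same bound in $L^2$. By \eqref{M}, so does $M$ in $L^2(B_{3r})$. Let $J$ be $[0,1]$ with the exceptional component of $B_{3r}$ removed, if there is one. Integrating \eqref{disp} from the walls, we obtain
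\begin{equation}\label{march}
Z:=\|u\|_{L^2(J)}+\|\phi\|_{L^\infty(J)}\lesssim p+E_0+o(E_1).
\end{equation}
To prove \eqref{resa}, it remains to show that
\begin{equation}\label{pbound}
p\lesssim E_0+o(E_1).
\end{equation}

\subsection{Case of a non-critical value}

Suppose that $c_\infty$ is not a critical value. Then \eqref{disp} holds on $[0,1]$, and $\int\chi\psi+\int HM=0$. By \eqref{M}, \eqref{fast} and \eqref{slow2}, this reads
\begin{equation}\label{scalar}
\mathcal D\,\Pi=\int H\tilde f+\cO\big(\ell^{-1/2}\|F\|+E_2\sqrt{\log k}\big)+o(p),
\end{equation}
where
$$\mathcal D=ik^{1/3}\cW(k^{-2/3}\zeta)+\int g\Theta+\int H .$$
If $c_\infty\neq0$, then $\mathcal D\to\cP(c_\infty)$ by \eqref{Wlarge}, Lemma \ref{lem-Theta} and \eqref{P}. This limit is nonzero by admissibility. If $c_\infty=0$, the two integrals are $o(1/\rho_0)$. By admissibility and \eqref{Wlarge}, the first term of $\mathcal D$ then has modulus at least a constant times $k^{1/3}/(1+k^{1/3}|c|)=1/\rho_0$. In both cases $|\mathcal D\Pi|\gtrsim p$, and \eqref{pbound} follows.

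\subsection{Case of a critical value}

Suppose that $c_\infty$ is a critical value, and let $y_*$ be the corresponding critical point of $U$. Then $\ell\to0$ and $p\approx|\Pi|$. Let $\mathcal J$ be convolution with an even mollifier of width $\ell$, and put $\varphi=\mathcal J\phi$ and $b=\R c$. On the two sides of $y_*$, choose points $y_1,y_2\in B_{5r}\setminus B_{4r}$ at which $|\varphi|+|\varphi'|\lesssim Z$. We shall use
\begin{equation}\label{ell}
\min\big(\ell^{1/2}\|d\omega\|,\ell^{3/2}\|d\omega'\|\big)\lesssim E_1,\qquad\ell\|d\omega\|\le E_0+\ell^{1/2}E_1 .
\end{equation}

Differentiating and mollifying \eqref{M} gives, on $[y_1,y_2]$,
$$(U-b)\varphi''-U''\varphi=\mathcal J(\tilde f'-ih^3\omega'')+i(\I c)\varphi''+[U,\mathcal J]\omega-[U'',\mathcal J]\phi .$$
The first two terms on the right are $\cO(E_0+E_1)$ by the Cauchy--Schwarz inequality. The last is $\cO(\ell\|d\omega\|)$. In the third, write $U(y)-U(y-z)=U'(y)z+\cO(z^2)$. The mollifier has zero first moment, so the linear part is bounded by the minimum in \eqref{ell}. The remainder is $\cO(\ell^{3/2}\|d\omega\|)$. Also $|\varphi'|+|\varphi''|\lesssim k^{1/2}E_0$. Lemma \ref{lem-crit} thus applies, with $E\approx E_0+E_1+Z$ and $s\to0$.

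Next, $\tilde M-\mathcal JM=\cO(\ell\|d\omega\|)$, while $\mathcal JM=-\Pi+\cO(E_0+hE_1)$. Hence
$$|\Pi|\lesssim E_0+o(E_1+Z).$$
With \eqref{march}, this proves \eqref{pbound}. Finally $|u-\varphi'|\lesssim E_1$ by \eqref{ell}, so Lemma \ref{lem-crit} also gives
\begin{equation}\label{ucrit}
|y-y_*||u(y)|\lesssim(\log k)(E_0+E_1)\qquad\text{on }[y_1,y_2].
\end{equation}

\subsection{Bound on the vorticity}

Where $\chi=1$ we have $\omega=U'\psi+U''u/U'$. By \eqref{fast}, \eqref{slow1}, \eqref{march} and \eqref{pbound}, the norm of $\omega$ on this set is $\cO(k^{1/4}(E_0+E_1))$. On a component $I_*$ of $B_{4r}$, with critical point $y_*$, we use
$$\|\omega\|_{L^2(I_*)}\lesssim\eta^{-1}\|u\|_{L^2(I_*\cap\{|y-y_*|>\eta\})}+\eta\|\omega'\|_{L^2(I_*)} .$$
This follows by scaling on intervals of length $4\eta$, since an affine function is determined by its values on a subinterval. By \eqref{march} or \eqref{ucrit}, the right side is at most a constant times
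$$\eta^{-3/2}(\log k)(E_0+E_1)+\eta k^{1/2}E_1 .$$
The choice $\eta=k^{-1/5}$ gives \eqref{resb}. Proposition \ref{prop-res} is proved.

\section{Variable profiles}

Let $u_0$ be as in Theorem \ref{thm-wp}, and let $\mathcal U=\{u_0(x,\cdot):x\in\TT\}$. By \eqref{Wlarge}, the zeros of $\cW$ are uniformly bounded on $\mathcal U$. Hence $\Omega=\{\R\zeta\ge\Gamma_0k^{2/3}\}$ is admissible for some $\Gamma_0$. If the profiles are wall stable, we take $\Gamma_0=0$. We consider real coefficients $U(t,x,y)$ that vanish at the walls and satisfy
\begin{equation}\label{coef}
\|U\|_{L^\infty H^{2,4}}+\|U_t\|_{L^\infty H^{2,2}}\le K,\qquad\sup_{t,x}\|U(t,x,\cdot)-u_0(x,\cdot)\|_{C^3}\le r_0 .
\end{equation}
The constant $r_0$ is small and depends only on $u_0$. In this section, $\|\cdot\|_X$ and $\|\cdot\|_{H^1}$ denote the norms of $L^2_{t,x}X$ and $L^2_{t,x}H^1_0$.

\begin{proposition}\label{prop-lin}
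Let $\Gamma\ge\Gamma_0$, and let $T$ be small, depending on $K$ and $\Gamma$. For $f\in L^2_{t,x}H^1_0$, the problem
$$\mathcal Lw:=w_t+\Gamma\jb D^{2/3}w+q(U,w_x)+P-w_{yy}=f,\qquad w(0)=0,$$
has a unique solution $w=\cS f\in L^2_{t,x}X$ on $(0,T)$. It satisfies
$$\|w\|_X\le o(1)\|f\|_{H^1},\qquad\Gamma\|\jb D^{2/3}dw_y\|+\sup_t\|w\|_{H^{-1,1}}\le C\|f\|_{H^1}.$$
Here $o(1)\to0$ as $T\to0$, uniformly in $U$, and $C$ depends on $K$ but not on $\Gamma$.
\end{proposition}

\subsection{One frequency block}

Fix a smooth function $\xi:\RR\to[1/4,4]$ with $\xi(s)=s$ on $[1/2,2]$ and $\xi=1$ outside a compact set. For $N=\pm2^n$, let $T_N=N\xi(D/N)$. This is a bounded substitute for $D$ whose symbol has size $|N|$ everywhere. Extend $U$ to $t\in\RR$ by its values at $0$ and $T$. For $\gamma\ge1$, put $\gamma_N=\gamma+\Gamma|N|^{2/3}$ and consider
\begin{equation}\label{block}
u_t+(\gamma+\Gamma\jb{T_N}^{2/3})u+q(U,iT_Nu)+P-u_{yy}=f,\qquad\int_0^1u\,dy=0,
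\end{equation}
with no condition on the mean of $P(t,x)$.

\begin{lemma}\label{lem-block}
Let $|N|\ge N_0(K,\Gamma)$, and let $u\in L^2(\RR\times\TT;H^2\cap H^1_0)$, with $u_t\in L^2$, solve \eqref{block}. Then
\begin{equation}\label{blockest}
\gamma_N\|d\omega\|^2+\|d\omega_y\|^2+|N|^{1/3}\|\omega\|^2\le\frac{C\|f\|_{H^1}^2}{\gamma_N+|N|^{1/3}},
\end{equation}
with $C$ independent of $N$, $\gamma$ and $\Gamma$.
\end{lemma}

\begin{proof}
We write the proof for $N>0$, and take $N\ge\Gamma^3$. Up to constants, $T_N$ and $\Gamma\jb{T_N}^{2/3}$ are then convolutions with kernels whose first absolute moments are uniformly bounded. Their commutators with Lipschitz functions of $x$ are therefore uniformly bounded on $L^2$. Put $\mathcal E=\gamma_N\|d\omega\|^2+\|d\omega_y\|^2$.

\smallskip
\noindent{\bf Energy estimate.} Choose $\eps_0$ so that $d$ and $|\partial_y^2u_0|$ are bounded below where $|\partial_yu_0|\le5\eps_0$. Let $\eta$ and $\vartheta$ be smooth functions of $|\partial_yu_0|/\eps_0$, with values in $[0,1]$. We take $\eta=1$ on $[0,3]$ and $\eta=0$ on $[4,\infty)$, while $\vartheta=0$ on $[0,2]$ and $\vartheta=1$ on $[3,\infty)$. Set
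$$b=(1-\eta)d^2+\frac\eta{|U_{yy}|},\qquad\beta=bU_{yy}.$$
Then $b\approx d^2$ and $|b_y|\lesssim d$. Since $\beta=\pm1$ where $\eta=1$, we also have $|\beta_y|\le C_0\vartheta^2$, with $C_0$ depending only on $u_0$. Multiply the equation
$$\omega_t+(\gamma+\Gamma\jb{T_N}^{2/3})\omega+iUT_N\omega-iU_{yy}T_N\phi-\omega_{yy}=f_y$$
by $b\bar\omega$, integrate, and take real parts. No boundary terms appear. The transport term is a commutator, and so is $\cO(\|\omega\|^2)$. The function $b_t$ is bounded in $L^\infty_{t,x}L^2_y$ and vanishes near the walls, so it contributes $\cO(\|\omega\|^2+\|\omega\|\|d\omega_y\|)$. For the nonlocal term,
$$\R(i\beta T_N\phi,\omega)=-\R(i\beta T_Nu,u)-\R(i\beta_yT_N\phi,u),$$
and the first term on the right is again a commutator. After enlarging $C_0$, we obtain
\begin{equation}\label{energy}
\mathcal E\le C_0N\|\vartheta(u,\phi)\|^2+C\|\omega\|^2+C\|f\|_{H^1}\|d\omega\|.
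\end{equation}

\smallskip
\noindent{\bf Freezing the profile.} Take a partition $\sum\chi_\nu^2=1$ of $\RR\times\TT$ with bounded overlap, supports of diameter $\cO(N^{-1/2})$, and $|\nabla\chi_\nu|\lesssim N^{1/2}$. Let $U_\nu(y)$ be the profile of $U$ at a point of the support of $\chi_\nu$. Then $\chi_\nu u$ solves \eqref{block} with coefficient $U_\nu$ and source
\begin{align*}
f_\nu={}&\chi_\nu f+(\partial_t\chi_\nu)u+\Gamma[\jb{T_N}^{2/3},\chi_\nu]u\\
&+\chi_\nu q(U_\nu-U,iT_Nu)+q(U_\nu,i[T_N,\chi_\nu]u).
\end{align*}
Every term vanishes at the walls. By \eqref{bil}, \eqref{coef} and the bound $\sum_\nu|\chi_\nu(t,x)-\chi_\nu(t,x')|^2\lesssim N|x-x'|^2$,
$$\sum_\nu\|f_\nu\|_{H^1}^2\lesssim\|f\|^2_{H^1}+N\|\omega\|^2 .$$

The Fourier transform in $(t,x)$ turns each localized equation into \eqref{OS}, with $(k,\zeta)\in\Omega$, $k\approx N$ and $\R\zeta\approx\gamma_N$. Moreover $|U_\nu'|\ge\eps_0$ on the support of $\vartheta\chi_\nu$. Apply Proposition \ref{prop-res}, then square, integrate and sum. With
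$$\mathcal E_0=\frac{\|f\|_{H^1}^2}{\gamma_N+N^{2/3}}+N^{1/3}\|\omega\|^2$$
and an absolute constant $C_1$, the result is
\begin{align*}
N\|\vartheta(u,\phi)\|^2&\le C\mathcal E_0+C_1\eps^2\mathcal E,\\
N^{1/3}\|\omega\|^2&\le CN^{-1/15}(\log N)^2(\mathcal E_0+\mathcal E).
\end{align*}
Fix $\eps$ so that $C_0C_1\eps^2\le1/2$; this determines $r_0$. For large $N$, \eqref{energy} now gives
$$\mathcal E+N^{1/3}\|\omega\|^2\lesssim\frac{\|f\|_{H^1}^2}{\gamma_N+N^{2/3}}+\|f\|_{H^1}\|d\omega\|.$$
Young's inequality yields \eqref{blockest}.
\end{proof}

\begin{remark}\label{rem}
{\em The same proof applies with fewer variables, for any nondegenerate reference profile and any admissible $\Omega$. If $U=U(t,y)$, take $T_N=N=k$ and $\Gamma=0$. Then \eqref{blockest} holds for functions of $(t,y)$, provided $\{k\}\times(\gamma+i\RR)\subset\Omega$. If $U=U(y)$, it holds for \eqref{OS} with $\gamma=\R\zeta$, provided $(k,\zeta)\in\Omega$.}
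\end{remark}

\subsection{The exact solver}

\begin{proof}[Proof of Proposition \ref{prop-lin}]
We first solve \eqref{block} among functions that vanish for $t<0$. Let $R_\gamma$ be its solution operator when $U=0$. By Lemma \ref{lem-stokes}, $R_\gamma$ has norm $\cO(\gamma^{-1/4})$ from $L^2_{t,x}H^1_0$ to $L^2_{t,x}H^2$, and it is continuous in $\gamma$. Writing $u=R_\gamma g$, we must invert
$$g\mapsto g+q(U,iT_NR_\gamma g)$$
on $L^2_{t,x}H^1_0$. For fixed $N$, this map is invertible when $\gamma$ is large. By \eqref{blockest}, it is bounded below uniformly in $\gamma\ge1$. The method of continuity makes it invertible for all $\gamma\ge1$.

Take $\gamma=1/T$, multiply by $e^{\gamma t}$, and restrict to $(0,T)$. We obtain a solution operator $\cS_N$ for \eqref{block} with $\gamma=0$ and zero datum. The solution is unique by Gronwall's lemma, since $T_N$ is bounded. By \eqref{blockest},
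\begin{equation}\label{SN}
(T^{-1}+|N|^{1/3})^{1/2}\|\cS_Nf\|_X+\Gamma|N|^{2/3}\|d\partial_y\cS_Nf\|\lesssim\|f\|_{H^1}.
\end{equation}

Take a smooth dyadic partition $\Delta_0^2+\sum_{|N|\ge N_0}\Delta_N^2=1$, where the symbol of $\Delta_N$ is supported in $1/2\le k/N\le2$. Let $T_0$ be a compactly supported multiplier equal to $D$ on the support of $\Delta_0$. By \eqref{semi}, the corresponding problem in $\mathcal H$ has a solution operator $\cS_0$ of norm $o(1)$ into $L^2_{t,x}H^2$. Summing over all blocks,
$$\mathcal L\sum_N\Delta_N\cS_N\Delta_Nf=f+\sum_N[q(U,\cdot),\Delta_N]\,iT_N\cS_N\Delta_Nf .$$
For $N\neq0$ the commutator has norm $\cO(1/|N|)$ on $L^2_{t,x}H^1_0$. By \eqref{SN}, the last sum is thus an operator of norm $o(1)$, and a Neumann series gives a solution. The bounds in $L^2_t$ follow from \eqref{SN} and almost orthogonality. The bound in $L^\infty_tH^{-1,1}$ is the energy estimate for $S+\Gamma\jb D^{2/3}$, with source $f-q(U,w_x)\in L^2_tH^{-1,0}$.

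For uniqueness, let $\mathcal Lw=0$. Then $\Delta_Nw=\cS_N[q(U,\cdot),\Delta_N]w_x$. By Friedrichs' commutator lemma, these sources are $\cO(\|w\|_{H^1})$. Summation gives $\|w\|_X\le o(1)\|w\|_X$, so $w=0$.
\end{proof}

\section{Construction of the solutions}

We now prove Theorem \ref{thm-wp}. If $\tau=0$, take $\Gamma=0$. Otherwise $\Gamma\ge\Gamma_0$ is chosen below, and $T\le\tau/(2\Gamma)$. For a Hilbert space $Y$ of functions of $y$, put
$$W_m(t,k)=\jb k^me^{(\tau-\Gamma t)\jb k^{2/3}},\qquad|w|_{m,Y}^2=\sum_kW_m^2\|\hat w(t,k)\|_Y^2 ,$$
and let $\|w\|_{m,Y}$ be the $L^2(0,T)$ norm of $|w|_{m,Y}$. Since $W_0(k+l)\le W_0(k)W_0(l)$, \eqref{bil} gives
\begin{equation}\label{prod}
|q(U,w_x)|_{m,H^1}\lesssim|U|_{1,X}|w|_{m+1,H^1}+|U|_{m,X}|w|_{2,H^1}.
\end{equation}

\subsection{Weighted estimates}

\begin{lemma}\label{lem-weight}
Given $K$, there are $\Gamma$ and $\eps_1>0$ such that the following holds for small $T$. Let $U$ satisfy \eqref{coef} and $\sup_t|U|_{4,H^2}\le K$, and let $f$ vanish at the walls. Consider
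\begin{equation}\label{lin}
w_t+q(U,w_x)+P-w_{yy}=f,\qquad w(0)=0,
\end{equation}
and the estimates
\begin{gather}
\|w\|_{m,X}\le o(1)\|f\|_{m,H^1},\qquad\sup_t|w|_{m-1,H^1}\le C\|f\|_{m,H^1},\label{w1}\\
\sup_t|w|_{m-2,H^2}\le CT^{1/4}\big(\|f\|_{m,H^1}+\sup_t|f|_{m-2,H^1}\big).\label{w2}
\end{gather}
Every solution with $\sup_t|w|_{4,H^2}<\infty$ satisfies them for $m=3$. If $\|U\|_{6,X}\le\eps_1$ and $\|f\|_{6,H^1}<\infty$, there is a solution that satisfies them for $m=6$.
\end{lemma}

\begin{proof}
Equation \eqref{lin} is equivalent to $\mathcal L(W_mw)=W_mf-\mathcal Cw$, where $\mathcal Cw=[W_m,q(U,\cdot)]w_x$. We have
$$|l|\,|W_m(k+l)-W_m(l)|\lesssim\begin{cases}W_1(k)W_m(l)(1+\tau\jb l^{2/3}),&|k|\le|l|/2,\\ W_m(k)W_1(l),&|k|>|l|/2.\end{cases}$$
The two bounds in \eqref{bil} therefore give
$$\|\mathcal Cw\|_{H^{0,1}}\lesssim|U|_{2,H^2}\big(|w|_{m,H^1}+\tau|dw_y|_{m+2/3,L^2}\big)+|U|_{m,X}|w|_{2,H^1}.$$
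Write $W_mw=\cS g$, and take the norm in $L^2(0,T)$. By Proposition \ref{prop-lin}, the first term on the right is $o(1)\|g\|_{H^1}$. The second is absent if $\tau=0$, and is $\cO(\tau/\Gamma)\|g\|_{H^1}$ otherwise. The last is $o(1)\|g\|_{H^1}$ if $m=3$. If $m=6$, it is $\cO(\eps_1)\|g\|_{H^1}$, by the bound in $L^\infty_tH^{-1,1}$.

Choose $\Gamma$ and $\eps_1$, and then $T$, so that $g\mapsto\mathcal Cw$ has norm at most $1/2$. This gives existence and \eqref{w1}. Since $W_m$ is nonincreasing in time, \eqref{w2} follows from Duhamel's formula, \eqref{semi} and \eqref{prod}.
\end{proof}

\subsection{Iterative construction}

Let $\mathcal K$ be the set of real functions $U$ that vanish at the walls, equal $u_0$ at $t=0$, and satisfy
\begin{gather*}
\|U\|_{6,X}\le\eps_1,\qquad\sup_t|U-u_0|_{4,H^2}\le1,\\
\|U_t\|_{L^\infty H^{2,2}}\le K_1,\qquad\|U\|_{L^\infty H^{2,4}}\le K_2 .
\end{gather*}
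The constants $K_1$, $K_2$, and $C_0$ below, depend only on the norm of the datum. They determine $K$, and then $\Gamma$ and $\eps_1$. The time $T$ is chosen last. By interpolation,
$$\|U(t)-u_0\|_{H^{2,15/4}}\lesssim(K_1t)^{1/8}K_2^{7/8},$$
so \eqref{coef} holds for small $T$. For $U\in\mathcal K$, let $u=u_0+w$, where $w$ solves \eqref{lin} with
$$f=\partial_y^2u_0-P_0-q(U,\partial_xu_0).$$
Compatibility ensures that $f$ vanishes at the walls. We check that $u\in\mathcal K$.

The first two bounds follow from \eqref{prod} and Lemma \ref{lem-weight} with $m=6$. The equation then gives $\|w_t\|_{L^\infty H^{4,0}}\le C(K)$. For the third bound, write
$$w(t)=\int_0^te^{-sS}u_1\,ds+\int_0^te^{-sS}\mathbb PG(t-s)\,ds,$$
where $u_1=f(0)$ and $G=q(u_0,\partial_xu_0)-q(U,u_x)$. By compatibility, $\jb D^2u_1$ lies in the domain of $S$. Extend $w$ and $G$ by zero to $t<0$, and let $\delta_\eta$ denote an increment of step $\eta$ in time. By \eqref{semi} and \eqref{bil},
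$$\sup_t\|\delta_\eta w\|_{H^{2,2}}\le C_0\eta+C(K)T^{1/4}\big(\eta+\sup_t\|\delta_\eta w\|_{H^{3,1}}\big).$$
The $H^{3,1}$ norm is controlled by the $H^{2,2}$ and $H^{4,0}$ norms. Hence $\|u_t\|_{L^\infty H^{2,2}}\le2C_0=:K_1$ for small $T$. Finally, the identity
$$u_{yyy}=u_{ty}+Uu_{xy}-U_{yy}\int_0^yu_x$$
and the bound $\|U\|_{H^{2,3}}\le C_0K_2^{1/2}$ give $\|u\|_{H^{2,4}}\le C_0(1+K_1+K_2^{1/2})$. This is at most $K_2$ if $K_2$ is large.

The set $\mathcal K$ is complete for the distance $\|\cdot\|_{3,X}$. The difference of the images $u,\tilde u$ of $U,\tilde U$ solves \eqref{lin} with source $-q(U-\tilde U,\tilde u_x)$. By \eqref{prod} and \eqref{w1}, the map $U\mapsto u$ is a contraction for small $T$. Its fixed point solves \eqref{HNS}. The construction is uniform for compatible data near $u_0$.

Now let $\tilde u$ be another solution with $\sup_t|\tilde u|_{4,H^2}<\infty$, and let $z_0=u_0-\tilde u_0$. Then $z=u-\tilde u-z_0$ solves \eqref{lin} with $U=u$ and
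$$f=\partial_y^2z_0-(P_0-\tilde P_0)-q(u,\partial_xz_0)-q(z+z_0,\tilde u_x).$$
Apply \eqref{w1} and then \eqref{w2}, with $m=3$. The terms that contain $z$ are absorbed for small $T$, and we obtain the Lipschitz estimate. Taking $z_0=0$, replacing $\tau$ by $\tau/2$, and repeating on successive short intervals gives uniqueness. Theorem \ref{thm-wp} is proved.

\section{Study of the dispersion relations}

\subsection{Unstable eigenvalues}

Let $U$ be as in Theorem \ref{thm-ip}. Put $\alpha=1$ in case (a) and $\alpha=2/3$ in case (b).

\begin{proposition}\label{prop-eig}
There is $\gamma_1>0$ such that $\{\R\zeta=\gamma_1k^\alpha\}$ is admissible for $\{U\}$ and such that, for all large $k$, \eqref{OS} with $f=0$ has a nonzero solution for some $\zeta$ with $\R\zeta>\gamma_1k^\alpha$ and $|\zeta|\lesssim k^\alpha$.
\end{proposition}

\begin{proof}
Write $\zeta=k^\alpha z$. Let $\mathcal F(z)=\cP(iz)$ in case (a), and $\mathcal F=\cW$ in case (b). Let $z_0$ be a zero with $\R z_0>0$. Choose $\gamma_1\in(0,\R z_0)$ which is not the real part of any zero. Choose also a closed disc about $z_0$, contained in $\R z>\gamma_1$, with no zero on its boundary. The line and the circle both define admissible sets.

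Suppose that the disc contains no eigenvalue, for a sequence $k\to\infty$. Fix $\tilde f\in C_c^\infty(B_{2r})$, so that $F=0$ in \eqref{weak}. Problem \eqref{OS} is a relatively compact perturbation of the Stokes problem. It is therefore uniquely solvable in the disc, and $\Pi$ is holomorphic in $z$.

On the circle, Remark \ref{rem} gives $E_0+E_1\lesssim k^{1/6}$. Then \eqref{resb} gives $E_2\lesssim k^{-1/30}\log k$. Hence \eqref{scalar} shows that $p$ is bounded and that, uniformly on the circle,
$$\Pi\to\frac1{\mathcal F(z)}\int\frac{\tilde f}{(U-iz)^2}\ \ \text{in case (a)},\qquad ik^{1/3}\Pi\to\frac1{\mathcal F(z)}\int\frac{\tilde f}{U^2}\ \ \text{in case (b)}.$$
By the maximum principle, the limit extends holomorphically to the disc. But $\tilde f$ can be chosen so that the integral is nonzero at $z_0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-ip}}

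The shear solution satisfies $u^s\in C_tH^4$ and $u^s_t\in C_tH^2$, because $U$ is compatible. We may decrease $T$ so that $u^s$ stays close to $U$ in $C^3$. Set $u^s=U$ for $t<0$. For a large integer $k$, let $\gamma=\gamma_1k^\alpha$, and let $(\zeta,e_k)$ be the eigenpair of Proposition \ref{prop-eig}, with $\|e_k'\|=1$. Differentiating \eqref{OS} gives $\|e_k\|_{H^m}\lesssim k^m$.

We first construct the data. The function $w_1=2\R(e^{ikx}e_k)$ satisfies the linearized compatibility conditions, as one sees by evaluating \eqref{OS} at the walls and integrating it. Fix $\vartheta\in C_c^\infty(0,1)$ with $\int\vartheta=0$ and $\int U\vartheta=1$. For small $\eps$, the equation
$$2g(x)+\int_0^1(\eps w_1+g(x)\vartheta)^2\,dy=0$$
has a real solution that is holomorphic and $\cO_k(\eps^2)$ on $|\I x|<1$. Then $u_0^\eps=U+\eps w_1+g\vartheta$ satisfies $\int(u_0^\eps)^2dy=\int(U^2+2\eps Uw_1)\,dy$, so it is compatible. For small $\eps$,
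\begin{equation}\label{datasize}
\|e^{\tau\jb D^{1/\sigma}}(u_0^\eps-U)\|_{H^{m,m}}\lesssim\eps k^{2m}e^{\tau\jb k^{1/\sigma}}.
\end{equation}

Suppose that, along a sequence $\eps\to0$, there are solutions with $\sup_{t\le T}\|u^\eps-u^s\|_{H^{1,2}}\le\Lambda\eps$. By \eqref{bil}, the quadratic term is $\cO(\eps^2)$. A subsequence of the $k$-th Fourier coefficients of $(u^\eps-u^s)/\eps$ then converges weakly to a solution of
$$w_t+ikq(u^s,w)+P-w_{yy}=0,\qquad w(0)=e_k,\qquad\sup_{0\le t\le T}\|w\|_{H^2}\lesssim\Lambda .$$
Extend it by $w=e^{\zeta t}e_k$ for $t<0$. It is then a solution on $(-\infty,T)$.

Let $\theta(t)$ be smooth, equal to $1$ for $t\le T/2$ and to $0$ near $T$. Since $\R\zeta>\gamma$, the function $\theta e^{-\gamma t}w$ is square integrable on $\RR$. Remark \ref{rem} applies to it, with source $\theta'e^{-\gamma t}w$. Keeping only negative times on the left of \eqref{blockest}, we get
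$$k^{-1/2}\lesssim\|e^{(\zeta-\gamma)t}\|_{L^2(-\infty,0)}\lesssim e^{-\gamma T/2}\Lambda .$$
Thus there is $c_T>0$, independent of $k$, such that for all sufficiently small $\eps$ any solution satisfies
$$\sup_{t\le T}\|u^\eps-u^s\|_{H^{1,2}}\ge c_T\,\eps\,k^{-1/2}e^{\gamma_1k^\alpha T/2}.$$
Since $\alpha>1/\sigma$, comparison with \eqref{datasize} proves the theorem: take $k$ large, and then $\eps$ small.

\subsection{Wall shears of opposite signs}

We prove Theorem \ref{thm-ex}(ii). By scaling we may assume $|\lambda_0|=1$. Then $\kappa\to0$ as $\lambda_1/\lambda_0\to-1$. Put $\zeta=|2/\kappa|^{2/3}z$. By \eqref{Wlarge},
$$\kappa^{-1}\zeta\cW(\zeta)\to1\mp iz^{-3/2}\qquad\text{as }\kappa\to0^\pm,$$
locally uniformly in $\R z>0$. The limit vanishes at $z=e^{\pm i\pi/3}$. Hurwitz's theorem gives a zero of $\cW$ with $\zeta\sim|2/\kappa|^{2/3}e^{\pm i\pi/3}$.

\subsection{Wall shears of the same sign}

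We prove Theorem \ref{thm-ex}(i). By conjugation we may assume $\lambda_0,\lambda_1>0$. We use the following result of Romanov \cite{Rom}, in the form given in \cite[Lemmas 8.1 and 8.2]{CLWZ}:
\begin{quote}
The function $A_0(z)=\int_{e^{i\pi/6}z}^\infty Ai(s)\,ds$ has no zero in $\I z\le0$, and $\R(A_0'/A_0)<0$ there.
\end{quote}
The formula for $a$ gives $\mu(\zeta,1)=(A_0/A_0'')(-i\zeta)$, and $\mu(\zeta,\lambda)=\lambda^{-2/3}\mu(\lambda^{-2/3}\zeta,1)$. Hence $\cW$ has no zero in $\R\zeta\ge0$ when $\lambda_0=\lambda_1$. By \eqref{Wlarge}, no zero can arrive from infinity as the $\lambda_j$ vary. By the argument principle, it suffices to exclude zeros $\zeta=-ir$ with $r$ real.

Let $F(r)=A_0(-r)$. Then $F'''=-irF'$ and $\R(F\bar F')>0$, and $\mu(-ir,1)=F/F''$. Put
$$Y=\I(F\bar F''),\qquad Q=|F''|^2,\qquad j=\I(F'\bar F''),$$
so that $\I\mu(-ir,1)=Y/Q$. The equation for $F$ gives
$$j'=r|F'|^2,\qquad Q'=2rj,\qquad Y'=j+r\R(F\bar F').$$
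These functions decay rapidly as $r\to-\infty$. Hence $j<0$ and $Y<0$ for $r\le0$, and $\I\cW(-ir)<0$ there.

For $r>0$, $\cW(-ir)$ is a positive multiple of $V(r_0)+V(r_1)$, where $r_j=r\lambda_j^{-2/3}$ and $V(r)=r^{5/2}\mu(-ir,1)$. This sum cannot vanish if
\begin{equation}\label{V}
\R V>0\ \text{ and }\ \I V>-\tfrac12\ \text{ on }(0,1],\qquad\I V\ge\tfrac12\ \text{ on }[1,\infty).
\end{equation}
To check \eqref{V}, write $F=\sum F_nr^n$. We have
\begin{gather*}
F_0=\tfrac13,\qquad F_1=Ai(0)e^{i\pi/6},\qquad F_2=-\tfrac12Ai'(0)e^{i\pi/3},\\
F_{n+3}=\frac{-inF_n}{(n+1)(n+2)(n+3)},
\end{gather*}
where $Ai(0)=0.355028\ldots$ and $-Ai'(0)=0.258819\ldots$. The sums of the moduli of the coefficients of $F$ and $F''$ are less than $0.8373$ and $0.5384$. Multiply the series, and bound the terms of degree at least six by products of moduli. For $0\le r\le1$ this gives, with coefficients rounded to four places,
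\begin{align*}
\R(F\bar F'')&=.0431+.0796r+.0631r^2+.0249r^3+.0019r^4-.0034r^5+e_1,\\
Y&=-.0747-.0459r+.0512r^2+.0774r^3+.0431r^4+.0120r^5+e_2,\\
Q&=.0670-.0459r^2+.0315r^4+.0212r^5+e_3,
\end{align*}
where $|e_1|,|e_2|\le.015r^6$ and $|e_3|\le.019r^6$. On $(0,1]$ we thus have $\R V>0$, $Q>.05$, and
$$Y\ge-.075-.046r+.051r^2+.077r^3+.040r^4\ge-.167(1-r).$$
The last step uses the tangent to the convex polynomial at $r=2/3$. Since $r^{5/2}(1-r)\le4/27$, we get $\I V>-1/2$ on $(0,1]$. Finally, $2Y(1)\ge.094>Q(1)$, and
$$\Big(Y-\frac Q{2r}\Big)'=r\R(F\bar F')+\frac Q{2r^2}>0 .$$
Hence $\I V\ge r^{3/2}/2$ for $r\ge1$, which completes the proof of \eqref{V}.

\subsection{Examples}

We prove Theorem \ref{thm-ex}(iii).

\smallskip
\noindent{\bf Class III.} Let $U''\ne0$ on $(0,1)$. Then $U$ is nondegenerate and $\lambda_0\lambda_1>0$, so it is wall stable. Suppose that $\cP(c)=0$ with $\I c>0$. Then $\phi=(U-c)\int_0^y(U-c)^{-2}$ vanishes at both walls and solves $\phi''=U''\phi/(U-c)$. Rayleigh's identity $\I c\int U''|\phi|^2|U-c|^{-2}=0$ gives a contradiction. Real zeros are excluded by \eqref{plem} inside the range of $U$, and by positivity outside it. The profile $\sin\pi y$ is an example with $U''(0)=U''(1)=0$.

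\smallskip
\noindent{\bf Class II.} Write $c=(z+z^{-1})/2$ with $|z|<1$. For real $\nu$, the residue theorem gives
$$\cP_\nu(c):=\frac1{2\pi}\int_0^{2\pi}\frac{1+\nu\cos2\theta}{(\sin\theta-c)^2}\,d\theta=\frac{4z^2\big(1+(1-3\nu)z^2+\nu z^4\big)}{(1-z^2)^3}.$$
Take $\nu=1/3$. Then $|\cP_\nu(c)|\gtrsim(1+|c|)^{-2}$ for $\I c\ge0$, and $\I\cP_\nu(\frac12+i0)=2/(9\sqrt3)>0$. Define a profile parametrically, for $\pi/6\le\theta\le13\pi/6$, by
$$U=\sin\theta-\tfrac12,\qquad\frac{dy}{d\theta}=\frac{C_\eps}{2\pi}\big(1+\nu\cos2\theta+w_1(\theta)+2\pi\eps w_2(\theta)\big).$$
The constant $C_\eps$ makes $y$ run from $0$ to $1$. The function $w_1$ is smooth, $2\pi$-periodic, uniformly small, and odd under $\theta\mapsto\pi-\theta$. It is chosen so that $1+\nu\cos2\theta+w_1$ is a constant multiple of $\cos\theta$ near $\pi/6$. The function $w_2$ is supported near the left endpoint, where it equals $\eta(U)\cos\theta$ for a smooth cutoff $\eta$ equal to $1$ near $0$.

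For small $\eps>0$, this profile is smooth and is linear near both walls. Its critical values are $1/2$ and $-3/2$. Moreover $\kappa=C_\eps\eps\neq0$, and $\lambda_1/\lambda_0\to-1$ as $\eps\to0$. The profile is therefore nondegenerate, and $\cW$ has a zero in $\R\zeta>0$. By symmetry $w_1$ does not contribute to $\cP$, so
$$C_\eps^{-1}\cP(c)=\cP_\nu(c+\tfrac12)+\eps\Big(-\frac1c+\int_0^\infty\frac{\eta'(s)}{s-c}\,ds\Big).$$
Since $\I(-1/c)\ge0$, the imaginary part is positive on a fixed half-disc about $c=0$. Outside that half-disc, the bracket is $\cO((1+|c|)^{-2})$ and the first term dominates. Thus $U$ is inviscid stable and belongs to class II.

\smallskip
\noindent{\bf Class I.} Repeat the construction with $\nu=-1/3$. Now $\cP_\nu$ vanishes at $z^2=3-2\sqrt3\in(-1,0)$, which gives a point $c$ on the positive imaginary axis. By Hurwitz's theorem, $\cP$ has a zero in $\I c>0$ for small $\eps$.

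\end{document}
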